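\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cV}{\mathcal V}
\newcommand{\cF}{\mathcal F}
\newcommand{\bk}{\backslash}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Sharp-Cutoff Counting in Kleinian Sphere Packings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We count the spheres of bend less than $T$ in a bounded Kleinian packing of $\mathbb S^n$ whose residual set has dimension $\delta$. Each Laplace eigenvalue below $n^2/4$ contributes a main term, and we show that the remainder is $O(T^{\delta-\eta+\eps})$ with $\eta=\min\{\delta-n/2,\ \delta/(\delta+2)\}$. For Apollonian circle packings the count is therefore $cT^\delta+O(T^{1+\eps})$, so the error reaches the tempered spectrum; the previous exponent was $1.15\ldots$. The tempered bound $O(T^{n/2+\eps})$ also holds for almost every M\"obius image of any Kleinian packing, although it fails for some packings in each dimension $n\ge4$. The main tool is a mean square estimate at high frequency, proved by induction on scales.
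\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the remainder in the counting problem for Kleinian sphere packings. Let $n\ge2$, and let $\cP$ be an infinite family of disjoint open round balls in $\mathbb S^n=\partial\HH^{n+1}$ that leaves uncovered only a nowhere dense set $\Lambda$, the residual set. Kapovich and Kontorovich \cite{KK} call $\cP$ a \emph{Kleinian packing} when $\Lambda$ is the limit set of a geometrically finite group $\Gamma$ of isometries of $\HH^{n+1}$. Such a \emph{symmetry group} permutes the balls. The Hausdorff dimension $\delta$ of $\Lambda$ satisfies $n-1<\delta<n$; see \cite[\S1]{KL}.

Identify $\mathbb S^n$ with $\R^n\cup\{\infty\}$, and suppose that $\cP$ is \emph{bounded}, meaning that one of its balls contains $\infty$. Writing $b(B)$ for the bend, or signed inverse radius, of a ball $B$, we study
\[
N_\cP(T):=\#\{B\in\cP: b(B)<T\}.
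\]
The answer is governed by the Laplacian $\Delta$ on $L^2(\Gamma\bk\HH^{n+1})$. By theorems of Patterson, Sullivan \cite{Sul} and Lax--Phillips \cite{LP}, its spectrum below $n^2/4$ is a finite set of eigenvalues $s_j(n-s_j)$, where
\[
\delta=s_0>s_1>\dots>s_k>n/2 .
\]

For the Apollonian packing, where $n=2$ and $\delta=1.3056\ldots$, Boyd \cite{Boyd} found the exponent of growth, and Kontorovich and Oh \cite{KO} proved that $N_\cP(T)\sim cT^\delta$. Vinogradov \cite{Vin} and Lee and Oh \cite{LO} obtained power savings. Kontorovich and Lutsko \cite{KL} treated all Kleinian packings. Assuming that no nonspherical complementary series occur, they saved $T^{\eta}$ with
\begin{equation}\label{eq:KL}
\eta=\frac{2}{n+3}(\delta-s_1).
\end{equation}
(If $k=0$, read $s_1=n/2$ and allow a logarithm.) For $n=2$, Edwards \cite{Edw} recently extracted a main term from each $s_j$, with remainder $O(T^{(\delta+1)/2}(\log T)^{1/4})$. His saving is the case $n=2$ of
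\begin{equation}\label{eq:LP}
\eta=\frac{2}{n+2}\Big(\delta-\frac n2\Big),
\end{equation}
the exponent of Lax and Phillips \cite{LP} for counting orbit points in a ball. With a smooth cutoff one saves the full $\delta-n/2$, as in \cite{KL}, and it is natural to ask whether the same is true with a sharp cutoff. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $\cP$ be a bounded Kleinian packing of $\mathbb S^n$. There are constants $c_0>0$ and $c_1,\dots,c_k$ such that, for every $\eps>0$,
\begin{equation}\label{eq:main}
N_\cP(T)=\sum_{j=0}^k c_jT^{s_j}+O\big(T^{\delta-\eta+\eps}\big),
\qquad
\eta=\min\Big\{\delta-\frac n2,\ \frac{\delta}{\delta+2}\Big\}.
\end{equation}
\end{theorem}

Since $\delta<n$, this $\eta$ is strictly larger than both \eqref{eq:KL} and \eqref{eq:LP}, for every packing. No hypothesis on complementary series is needed. For circle packings with $\delta\le\sqrt2$ we obtain the full saving $\delta-1$. Kelmer, Kontorovich and Lutsko \cite{KKL} proved that $k=0$ for the Apollonian group, which gives the following.

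\begin{corollary}
Every bounded Apollonian circle packing satisfies
\[
N_\cP(T)=c_\cP T^\delta+O(T^{1+\eps}).
\]
\end{corollary}

The exponent $1+\eps$ replaces $1.18\ldots$ from \cite{KL,KKL} and $1.15\ldots$ from \cite{Edw}. For a general packing, we reach the tempered exponent once the point at infinity is chosen generically.

\begin{theorem}\label{thm:ae}
Let $\cP$ be any Kleinian packing of $\mathbb S^n$. For Haar almost every M\"obius transformation $g$, the image $\cP g$ is bounded and, for every $\eps>0$,
\[
N_{\cP g}(T)=\sum_{j=0}^k c_j(g)T^{s_j}+O_g\big(T^{n/2+\eps}\big).
\]
\end{theorem}

For lattices, almost-everywhere improvements of the remainder appear in \cite{CD,CDK}.

\begin{remark}
When $n\ge4$, the word ``almost'' cannot be removed. If all bends are integers, then $N_\cP$ is constant on each interval $(m,m+1]$, while the main term grows by $\gg m^{\delta-1}$. The remainder is then $\Omega(T^{\delta-1})$, and $\delta-1>n-2\ge n/2$. Bounded integral packings exist in all dimensions: take a superintegral packing from \cite{KK}, and move it by an element of its supergroup, which is a lattice, so that one of the balls contains $\infty$.
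\end{remark}

\begin{remark}
We do not know whether the remainder is $O(T^{1+\eps})$ for every circle packing with $\delta>\sqrt2$. Nor do we claim that $1$ is the true exponent for Apollonian packings. A smaller one would continue $\sum_B|b(B)|^{-s}$ holomorphically to a strip beyond the line $\Re s=1$, and our method does not address this.
\end{remark}

\subsection{Ideas in the Proof}\

\textbf{Previous Approach.} Smoothing the cutoff at relative scale $1/U$ costs $T^\delta/U$. What remains is to bound sums $\sum_{b(B)\asymp T}b(B)^{it}$ on average over $|t|\asymp H$, for $H$ up to $U$. The spectral theorem and Cauchy--Schwarz on the whole quotient lead to a bound of about $(TH)^{n/2}$, and so to \eqref{eq:LP}. We use spectral theory only for $H\le T^\eps$.

\textbf{New Ideas.} A ball of bend $T$ corresponds to a geodesic segment of length $\log T$ in the convex hull of $\Lambda$. Write $T=Q^2H$ and remove a piece of length $\log H$ from the middle of the segment. The two ends then decouple to accuracy $1/H$, and the sum becomes an inner product of two shorter sums. This inner product involves only the geodesics that stay near the hull for time $\log H$. We gain a factor $M(Q,H)$, the normalized mean square of the shorter sums over those geodesics.

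We estimate $M(Q,H)$ by playing two inequalities against each other. The first, a consequence of Plancherel's theorem, says that $M(Q,H)$ essentially decreases with $Q$. For the second we open the square and count pairs of balls with nearly equal bends. Tilting the geodesic changes the ratio of two bends at a definite rate, so the pairs can be counted at a coarser resolution, and that count is a mean square at lower frequencies. An induction then shows that the diagonal terms give the right bound up to $Q^\delta=H$, provided that $(n-\delta)(1+1/\delta)\le1$. We prove that this condition always holds for $n\ge3$. For $n=2$ it reads $\delta\ge\sqrt2$. For smaller $\delta$ we use $\sqrt2$ in its place, which is already enough to reach $T^{1+\eps}$.

Several ingredients have precedents. Cutting trajectories at time $\log H$ and using the two endpoints as dual variables is familiar from Dolgopyat \cite{Dol} and Dyatlov--Zahl \cite{DZ}. Diagonal and off-diagonal estimates averaged over $t$ occur in Naud's work on resonances \cite{Naud}. The tilting step is the transversality argument of projection theory \cite{Kau}, and the passage from pair counts back to frequencies is in the spirit of the high-low method \cite{GSW}.

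\subsection{Organization}
Section \ref{sec:prelim} sets up coordinates and proves a lower bound for $\delta$. Section \ref{sec:smooth} extracts the main terms. Section \ref{sec:ms} contains the mean square estimates, and Section \ref{sec:count} proves Theorems \ref{thm:main} and \ref{thm:ae}. Implied constants may depend on $\cP$, $\Gamma$ and $\eps$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Inversive Coordinates}
Give $\R\times\R^n\times\R$ the quadratic form $q(v)=|\beta|^2-b\hat b$, where $v=(b,\beta,\hat b)$, and let $\langle\cdot,\cdot\rangle$ be the associated bilinear form. If $b\neq0$ we put $x=\beta/b$, so that
\[
v=b\,(1,x,X),\qquad X=|x|^2-q(v)/b^2 .
\]
We identify $\HH^{n+1}$ with $\{q=-1,\ b>0\}$. Then $x$ and $y=1/b$ are upper half-space coordinates, and $-\langle z,z'\rangle=\cosh\dist(z,z')$. Write $o_y=(1/y,0,y)$ for the point at height $y$ above the origin, and $o=o_1$.

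A ball $B$ corresponds to the vector $v_B$ with $q(v_B)=1$ whose coordinates $b$ and $x$ are its bend and center. Disjoint balls satisfy $\langle v_B,v_{B'}\rangle\le-1$. Let $\Pi_B$ be the hyperplane bounded by $\partial B$. The function $\ell_B(z):=-\langle v_B,z\rangle$ is the hyperbolic sine of the signed distance from $z$ to $\Pi_B$, and it is negative on the side of $B$.

The full isometry group $G$ of $\HH^{n+1}$ acts linearly on the right. We use the elements
\begin{align*}
\tau_u&:(b,x)\mapsto(b,x-u),& a_P&:(b,x)\mapsto(b/P,Px),\\
j_Y&:(b,\beta,\hat b)\mapsto(\hat b/Y,\beta,Yb),& \bar\tau_\zeta&:=j_1\tau_\zeta j_1 .
\end{align*}
The involution $j_Y$ sends $o_y$ to $o_{Y/y}$, and $\bar\tau_\zeta$ acts by
\begin{equation}\label{eq:tilt}
b\mapsto bD,\qquad x\mapsto\frac{x-X\zeta}{D},\qquad D=1-2\zeta\cdot x+|\zeta|^2X.
\end{equation}

After a similarity, the ball of $\cP$ containing $\infty$ is $B_0=\{|x|>1\}$. The null vector $e:=(0,0,2)=v_{B_0}+o$ satisfies $b(v)=-\langle v,e\rangle$, and its stabilizer $\Gamma_e$ is finite. Let $\cV$ denote either of the $\Gamma$-invariant sets
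\[
\cV_1:=\{v_B:B\in\cP\},\qquad \cV_0:=e\Gamma .
\]
Since all bends are at least $-1$, we have
\begin{equation}\label{eq:inside}
\langle v,v_B\rangle\le1\qquad(v\in\cV,\ B\in\cP).
\end{equation}

Distinct $v,v'\in\cV$ satisfy $q(v-v')\gg1$. For $\cV_1$ this follows from disjointness. For $\cV_0$, note that $q(e-e\gamma)=2b(e\gamma)$ and $e\gamma=v_{B_0}\gamma+o\gamma$. Thus $b(e\gamma)\ge1$ if $\gamma$ moves $B_0$, and otherwise $b(e\gamma)=\cosh\dist(o,o\gamma)-1$, which is $\gg1$ unless $e\gamma=e$. Now, for vectors with a common value $q\in\{0,1\}$,
\[
q(v-v')=bb'|x-x'|^2+q\cdot(2-b/b'-b'/b).
\]
It follows that, uniformly in $g\in G$,
\begin{equation}\label{eq:sep}
bb'|x-x'|^2\gg1\qquad\text{for distinct }v,v'\in\cV g\text{ with }b,b'>0 .
\end{equation}

\subsection{The Convex Hull}\label{ss:hull}
For $A\ge0$, put
\[
\cK_A:=\{z\in\HH^{n+1}:\ell_B(z)\ge-A\text{ for all }B\in\cP\}.
\]
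Then $\cK_0$ is the convex hull of $\Lambda$, and $\cK_A$ is its closed neighborhood of radius $\operatorname{arsinh}A$. By geometric finiteness \cite{Bow}, $\Gamma\bk\cK_A$ has finite volume and is the union of a compact set and finitely many cusp regions.

To describe a cusp, move it to $\infty$. Its stabilizer acts cocompactly on an affine subspace $\R^d$, and $\Lambda$ lies in a tube around $\R^d$. Each component of the complement of the tube lies in a single ball of the packing, which must be a half-space. This forces $d\in\{n-1,n\}$. Hence the stabilizer contains a lattice $L$ of translations of rank $d$, with finite index. Apart from at most two half-spaces, the balls have bounded radii, and their centers are bounded modulo $L$.

Seen from a point $z$, the ball $B$ is a cap whose angular radius $\vartheta_B$ satisfies $\cot\vartheta_B=\ell_B(z)$. We write
\[
\rho_B(z):=\sin\vartheta_B=(1+\ell_B(z)^2)^{-1/2}.
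\]
The caps are disjoint, so only $O(1)$ hyperplanes $\Pi_B$ pass within distance $1$ of any point. They also cover almost every direction, because $\delta<n$.

\subsection{A Lower Bound for the Dimension}
Define the decreasing function
\[
\mu(\sigma):=(n-\sigma)(1+1/\sigma).
\]
If $n=2$, then $\mu(\sqrt2)=1$.

\begin{lemma}\label{lem:dim}
If $n\ge3$, then $\mu(\delta)\le1$.
\end{lemma}

\begin{proof}
Let $W$ be the volume of $\Gamma\bk\cK_0$ and $S$ the area of $\Gamma\bk\partial\cK_0$. The area is finite because $\Gamma\bk\cK_1$ has finite volume. We first show that
\begin{equation}\label{eq:miy}
W\ge\frac{n-1}{2n}\,S .
\end{equation}
This is a crude form of an inequality of Miyamoto \cite{Miy}, and we prove it using the shadows of Basmajian \cite{Bas}.

For $B'\ne B$, put $\kappa=-\langle v_B,v_{B'}\rangle\ge1$. The ray entering $\cK_0$ orthogonally at $p\in\Pi_B$ is $z_r=p\cosh r-v_B\sinh r$, and
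\[
\ell_B(z_r)=\sinh r,\qquad \ell_{B'}(z_r)=\ell_{B'}(p)\cosh r-\kappa\sinh r .
\]
The ray ends in $B'$ exactly when $\ell_{B'}(p)<\kappa$. So the shadows $\{p\in\Pi_B:\ell_{B'}(p)<\kappa\}$ are disjoint.

The projection of $v_{B'}$ to $v_B^\perp$ has $q=1-\kappa^2$. The level sets of $\ell=\ell_{B'}$ in $\Pi_B$ are therefore concentric spheres, or horospheres if $\kappa=1$. Modulo the stabilizer of the pair, $\ell$ is distributed with density proportional to $(\ell^2-\kappa^2+1)_+^{(n-2)/2}$. For $0<\theta<1$, the set $\{\ell<\theta\kappa\}$ thus fills a proportion at most $\theta^{n-1}$ of the shadow.

Put $h(p)=\min\{1,\inf_{B'}\ell_{B'}(p)/\kappa\}$. We have shown that $\{h<\theta\}$ has area at most $\theta^{n-1}S$, so $\int h\ge(1-1/n)S$. For $0<r<h(p)/2$ we have $\ell_{B'}(z_r)>\ell_B(z_r)$ for all $B'\neq B$. Such points lie in $\cK_0$ and determine $B$, $p$ and $r$. The volume element is $\cosh^nr\,dr\,dp$, and \eqref{eq:miy} follows.

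Now take the Rayleigh quotient of $(\cosh\dist(z,\cK_0))^{-(n-1/2)}$. With $I=\int_0^\infty\cosh^{1-n}r\,dr\le1$, we have $\int_0^\infty\tanh^2r\cosh^{1-n}r\,dr=I/n$. Hence
\[
\delta(n-\delta)\le\frac{(n-\frac12)^2SI/n}{W+SI}\le\frac{(2n-1)^2}{2(3n-1)} .
\]
For $n\ge4$ the right side is at most $(n-1)^2/n<\delta^2/(\delta+1)$, which gives $\mu(\delta)<1$. For $n=3$ it equals $25/16$, so $\delta>2.32$, and $\mu(2.32)<1$.
\end{proof}

\section{The Smooth Count}\label{sec:smooth}

Fix $\psi\in C_c^\infty(0,\infty)$ equal to $1$ on $[1/2,2]$, and put
\[
Z_T(t):=\sum_{B\in\cP,\ b(B)>0}\psi\big(b(B)/T\big)\,b(B)^{it}.
\]
In this section we reduce the counting problem to bounds for $Z_T(t)$ with $|t|\ge T^\eps$.

\begin{proposition}\label{prop:reduce}
There are constants $c_0>0$ and $c_1,\dots,c_k$ with the following property. If $\eps>0$ is small, $T$ is large and $T^\eps\le U\le T^n$, then
\[
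N_\cP(T)-\sum_jc_jT^{s_j}\ll\frac{T^\delta}{U}+T^{n/2+(n+3)\eps}
+\sup_{T/2\le T'\le2T}\ \int_{T^\eps\le|t|\le UT^\eps}|Z_{T'}(t)|\,\frac{dt}{|t|}.
\]
\end{proposition}

The proof uses the Dirichlet series $Z(s):=\sum_Br_B^s$, where $r_B=1/|b(B)|$. For $n=2$ the next lemma is due to Edwards \cite{Edw}, with sharper bounds. Like his proof, ours writes $Z(s)$ as a period of the resolvent.

\begin{lemma}\label{lem:zeta}
The series $Z(s)$ converges for $\Re s>\delta$ and continues meromorphically to $\Re s>n/2$. Its poles there are simple and lie among the $s_j$, and the residue at $\delta$ is positive. Moreover $Z(s)\ll|s|^{n/2+1}$ when $n/2+\eps\le\Re s\le n+1$ and $|\Im s|\ge1$.
\end{lemma}

\begin{proof}
Comparing volumes shows that the series converges for $\Re s\ge n$. Let $\chi$ be a smooth function of $|z|=(|x|^2+y^2)^{1/2}$ that equals $1$ for $|z|\le3$ and $0$ for $|z|\ge4$. Since $\cK_0\subset\{|z|\le1\}$, we have $\chi=1$ within distance $1$ of $\cK_0$. Put
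\[
u_s=\chi y^s,\qquad w_s=(\Delta-s(n-s))u_s,
\]
and let $U_s$ and $W_s$ be their sums over $\Gamma$.

The function $w_s$ is $O(|s|y^{\Re s})$ and is supported in the shell $3\le|z|\le4$. The closure of this shell avoids $\Lambda$, so it meets only finitely many of its translates. Thus $W_s$ is holomorphic in $\Re s>n/2$ with values in $L^2(\Gamma\bk\HH^{n+1})$, and $\|W_s\|\ll|s|$ in the stated strip. Also $u_s\ll e^{-\Re s\,\dist(o,z)}$. For $\Re s>n$, it follows that $U_s$ is bounded and integrable on the quotient, hence in $L^2$, and so $U_s=(\Delta-s(n-s))^{-1}W_s$.

Let $R>n+1$. Choose a point-pair invariant $0\le\omega\ll R^{n+1}$ of mass $1$, supported within distance $1/(4R)$. Convolution with $\omega$ multiplies $y^s$ by an entire function $\hat\omega(s)$, and $|\hat\omega(s)-1|\le1/2$ for $|s|\le R$. The $\Gamma$-invariant function
\[
\Theta(z)=\sum_B\int_{\Pi_B}\omega(z,p)\,dp
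\]
is $O(R)$ and is supported within distance $1$ of $\cK_0$. Its $L^2$ norm is therefore $O(R)$. For $\Re s>n$, unfolding gives
\[
\int_{\Gamma\bk\HH^{n+1}}U_s\Theta=\hat\omega(s)\sum_B\int_{\Pi_B}y^s\,dp=\hat\omega(s)\,c(s)\,Z(s),
\]
where, with $\boldsymbol\Gamma$ denoting Euler's function,
\[
c(s)=\int_{|x|<1}(1-|x|^2)^{(s-n-1)/2}dx=\pi^{n/2}\,\frac{\boldsymbol\Gamma((s-n+1)/2)}{\boldsymbol\Gamma((s+1)/2)} .
\]
The function $1/c(s)$ is holomorphic for $\Re s>0$ and is $O(|s|^{n/2})$ in the strip. The resolvent is meromorphic in $\Re s>n/2$, with simple poles at the $s_j$, and its norm is at most $|(2\Re s-n)\Im s|^{-1}$. This gives the continuation and, on taking $R\asymp|s|$, the bound.

By Landau's theorem the series converges for $\Re s>\delta$. If $\delta$ were not a pole, it would converge at some $\sigma\in(n-1,\delta)$. The $h$-neighborhood of $\Lambda$ would then have measure $\ll\sum_B\min(r_B^n,r_B^{n-1}h)\ll h^{n-\sigma}$, contradicting $\dim\Lambda=\delta$. The residue is positive since $Z(s)>0$ for $s>\delta$.
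\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:reduce}]
Put $c_j=s_j^{-1}\operatorname{Res}_{s_j}Z$ and $H_0=T^\eps$. Let $w\ge0$ be smooth, of mass $1$ and supported in $[-1,1]$, and set $\theta(u)=\int_{-\infty}^{Uu}w$. Then $N_\cP(T)$ lies between the values of $\sum_B\theta(\log T'r_B)$ at $T'=Te^{\pm2/U}$. At these points the main terms differ from their values at $T$ by $O(T^\delta/U)$. It suffices to estimate the smoothed sum.

Choose a Schwartz function $\phi$ with $\hat\phi=1$ on $[-1,1]$, and put $\phi_0(u)=H_0\phi(H_0u)$. Write $\theta=\theta^\sharp+\theta^\flat$, where
\[
\theta^\sharp(u)=\psi(e^{-u})(\theta-\theta*\phi_0)(u)=\frac{\psi(e^{-u})}{2\pi}\int_\R\big(1-\hat\phi(t/H_0)\big)\hat w(t/U)e^{itu}\,\frac{dt}{it}.
\]
The contribution of $\theta^\sharp$ is bounded by the integral in the proposition, plus $O(1)$ from the range $|t|>UH_0$.

The other part is
\[
\theta^\flat(u)=(1-\psi(e^{-u}))\mathbf 1_{u>0}+\psi(e^{-u})(\theta*\phi_0)(u).
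\]
It agrees with $\mathbf 1_{u>0}$ outside a fixed compact set, and its $m$-th derivative is $O_m(H_0^m)$. So $\widetilde\theta(s)=\int\theta^\flat(u)e^{-su}du$ is $O((H_0/|s|)^{n+2})$ for $n/2\le\Re s\le n+1$. The Fourier transform of $\psi(e^{-u})e^{-s_ju}$ decays rapidly, so $\int\theta^\sharp e^{-s_ju}du\ll_m H_0^{-m}$ for every $m$. Hence $\widetilde\theta(s_j)=1/s_j+O(1/U)$. Finally,
\[
\sum_B\theta^\flat(\log T'r_B)=\frac1{2\pi i}\int_{\Re s=n+1}Z(s)\widetilde\theta(s)T'^s\,ds .
\]
Shifting to $\Re s=n/2+\eps$ by Lemma \ref{lem:zeta} gives
\[
\sum_jc_jT'^{s_j}+O\big(T^\delta/U+T^{n/2+\eps}H_0^{n+2}\big).\qedhere
\]
\end{proof}

Both results of this section hold for every bounded packing: a similarity multiplies $Z(s)$ by an exponential, and the last proof used only Lemma \ref{lem:zeta}.

\section{Mean Square Estimates}\label{sec:ms}

Throughout this section, fix $\sigma$ with
\begin{equation}\label{eq:sigma}
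\delta<\sigma<n,\qquad \mu:=\mu(\sigma)\le1 .
\end{equation}
Then $\sigma>2n/3$, because $\sigma>n-1$ for $n\ge3$ and $\sigma\ge\sqrt2$ for $n=2$. For $Y\ge1$, put
\[
E_A(Y):=\{g\in\Gamma\bk G: o_y\in\cK_Ag\ \text{ for }1\le y\le Y\}.
\]
These sets shrink as $Y$ grows. For a weight $f\in C_c^\infty(\R^n\times(0,\infty))$ and $Q\ge1$, define a function on $\Gamma\bk G$ by
\[
F_{Q,t}(g;f):=\sum_{v\in\cV g,\ b>0}f(x,b/Q)\,b^{it},
\]
where $b$ and $x$ are the coordinates of $v$. A family $\cF$ of weights is \emph{bounded} if its members have a common compact support and their derivatives of each order are uniformly bounded. Given such a family, put $F^*_{Q,t}(g)=\sup_{f\in\cF}|F_{Q,t}(g;f)|$ and
\[
J_t(Q,Y):=\frac1{Q^n}\int_{E_A(Y)}F^*_{Q,t}(g)^2\,dg,\qquad
M(Q,H):=\frac1H\int_{H\le|t|\le2H}J_t(Q,H)\,dt .
\]
Here $dg$ is Haar measure, which is right invariant on $\Gamma\bk G$.

We suppress the \emph{data} $(\cF,A)$ from the notation. Each estimate below holds for all data on its left side, with suitable data on its right side. The new data and the implied constant depend on the old data and on $\sigma$, but never on $Q,Y,H,P$ or $t$. We will only chain together boundedly many such estimates.

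\begin{theorem}\label{thm:ms}
Let $\eps>0$ and $Q,H\ge1$. For both choices of $\cV$:
\begin{enumerate}
\item[(i)] $M(Q,H)\ll H^{-\mu+\eps}$ if $H^{1/\sigma}\le Q\le H^{1/\eps}$;
\item[(ii)] $J_t(Q,1)\ll1$ if $|t|\ge Q^\eps$.
\end{enumerate}
\end{theorem}

We first remove the supremum. Expand each $f\in\cF$ in a Fourier series $\sum\hat f(m)e_m$ on a large cube, and let $\chi$ be a cutoff equal to $1$ on the common support. The numbers $w_m=\sup_f|\hat f(m)|^{1/2}$ decay rapidly, so the weights $f_m=w_m\chi e_m$ form a bounded family. Each $f$ is a combination of the $f_m$ with coefficients at most $w_m$. Therefore
\begin{equation}\label{eq:nosup}
F^*_{Q,t}(g)^2\ll\sum_mw_m|F_{Q,t}(g;f_m)|^2,\qquad\sum_mw_m<\infty .
\end{equation}
So it is enough to prove upper bounds for one weight at a time, uniformly in bounded families.

\subsection{Geometric Estimates}
Call a vector \emph{$C$-central} if $|x|\le C$ and $b\ge1/C$.

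\begin{lemma}\label{lem:geom}
Given $A,C\ge1$, there are $A'$ and $Y_0$ such that the following hold for all $Y,P\ge1$.
\begin{enumerate}
\item[(i)] If $|\zeta|\le1/Y$, then $E_A(Y)\bar\tau_\zeta\subset E_{A'}(Y)$.
\item[(ii)] Let $g\in E_A(Y)$, $|u|\le CP$ and $g'=ga_P\tau_u$. If $\cV g'$ contains a $C$-central vector, then $g'\in E_{A'}(YP)$.
\item[(iii)] If $Y\ge Y_0$, and $\cV_1g$ and $\cV_0gj_Y$ both contain $C$-central vectors, then $g\in E_{A'}(Y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) holds because $\cosh\dist(o_y,o_y\bar\tau_\zeta)=1+y^2|\zeta|^2/2$.

For the other parts, suppose that $v$ and $v'$ have $|q|\le1$, that their inner products with every $v_Bg$ are at most $A$, and that $v$ and $v'j_Y$ are $C$-central, with first coordinates $b$ and $b'$. Then $v=b(1,O(1),O(1))$ and $v'=b'(O(1/Y),O(1),Y)$. For $1\le y\le Y$, the vector
\[
p=\frac{1}{yb}\,v+\frac{y}{Yb'}\,v'
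\]
satisfies $\langle p,v_Bg\rangle\le2CA$ for every $B$, and $pa_{1/y}=o+O(1/y+y/Y)$. Take $y_0$ large in terms of $C$. For $y_0\le y\le Y/y_0$, the vector $p$ is then a multiple, by a factor in $[1/2,2]$, of a point within distance $1$ of $o_y$. So $o_y$ is within bounded distance of $\cK_0g$. If $Y\ge Y_0:=y_0^2$, the same follows for all $1\le y\le Y$. With \eqref{eq:inside}, this proves (iii).

In (ii), the point $o_Ya_P\tau_u\in\cK_Ag'$ is within bounded distance of $o_{YP}$. This suffices if $YP<Y_0$. Otherwise apply the argument above to $g'$ and $YP$, with $v'=o_{YP}$.
\end{proof}

By a \emph{$Q$-box} we mean a set $\{|x|\le C,\ Q/C\le b\le CQ\}$, with $C$ a constant depending on the data.

\begin{lemma}\label{lem:apriori}
Let $\nu_Q(g)$ be the number of vectors of $\cV g$ in a $Q$-box. For $Q,Y\ge1$ and $m=1,2$,
\[
\int_{E_A(Y)}\nu_Q(g)^m\,dg\ll Q^{m\sigma}Y^{\sigma-n}.
\]
In particular, $J_t(Q,Y)\ll Q^{2\sigma-n}Y^{\sigma-n}$ for every $t$.
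\end{lemma}

\begin{proof}
Put $\varphi(z)=\sum_B\rho_B(z)^\sigma$. Since $\rho_B(o)\ll r_B$, Lemma \ref{lem:zeta} gives $\varphi(o)<\infty$. As $\rho_B(z)\le e^{\dist(o,z)}\rho_B(o)$, the function $\varphi$ is locally bounded. For $g\in E_A(Y)$, let $z=og^{-1}\in\cK_A$. We prove three claims:
\begin{enumerate}
\item[(a)] $\nu_Q(g)\ll Q^\sigma\varphi(z)$;
\item[(b)] the proportion of rays from $z$ whose point at distance $\log Y$ lies in $\cK_A$ is $\ll Y^{\sigma-n}\varphi(z)$;
\item[(c)] $\varphi\in L^3(\Gamma\bk\cK_A)$.
\end{enumerate}
The lemma follows from these by integrating first over the frames at $z$ and then over $\Gamma\bk\cK_A$, which has finite volume.

(a) If $vg$ lies in the box, then $-\langle v,z\rangle\ll Q$. For $v=v_B$ this gives $Q\rho_B(z)\gg1$, and the claim follows. A vector of $\cV_0$ has the form $v=v_B+p$ with $p\in o\Gamma\cap\Pi_B$. If $z'$ is the projection of $z$ to $\Pi_B$, then
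\[
-\langle v,z\rangle=\ell_B(z)+\frac{\cosh\dist(z',p)}{\rho_B(z)} .
\]
Thus $\cosh\dist(z',p)\ll Q\rho_B(z)$. The orbit $o\Gamma$ is uniformly separated, so each $B$ gives $O((Q\rho_B)^{n-1})$ points $p$, and none unless $Q\rho_B\gg1$. Since $\sigma>n-1$, the total is $\ll Q^\sigma\varphi(z)$.

(b) Almost every direction lies in the cap of some $B$, and $\vartheta_B\asymp\rho_B$ because $z\in\cK_A$. Follow the direction at angle $\vartheta<\vartheta_B$ from the center of the cap for a distance $r=\log Y$. At the resulting point,
\[
\ell_B=(\cosh r\cos\vartheta_B-\sinh r\cos\vartheta)/\rho_B .
\]
If $Y\rho_B\ge2$ and this value is at least $-A$, then $\cos\vartheta-\cos\vartheta_B\ll\rho_B/Y$, so $\vartheta_B-\vartheta\ll1/Y$. In all cases, $B$ contributes $\ll\min(\rho_B^n,\rho_B^{n-1}/Y)\le\rho_B^\sigma Y^{\sigma-n}$.

(c) Only the cusps need attention. Use the coordinates of \S\ref{ss:hull}. For large $y$, a ball with radius $r$ and center $x_B$ in these coordinates has $\rho_B(x,y)\asymp ry/(|x-x_B|^2+y^2)$. Finiteness of $\varphi$ at one point shows that $\sum r^\sigma$, taken over the bounded balls modulo $L$, converges. Summing over $L$ gives
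\[
\varphi(x,y)\ll1+y^{d-\sigma}.
\]
This is bounded if $d=n-1$. If $d=n$, we need $\int^\infty y^{3(n-\sigma)-n-1}dy<\infty$, which holds because $\sigma>2n/3$.
\end{proof}

\subsection{Rescaling}

\begin{lemma}\label{lem:rescale}
If $1\le P\le\min(Q,|t|^{1/2})$ and $1\le Y\le|t|/P$, then
\[
J_t(Q,Y)\ll J_t(Q/P,YP).
\]
\end{lemma}

\begin{proof}
If $t$ is bounded, so is $P$, and it can be absorbed into the data. So let $|t|$ be large, and put $\kappa=P/(2t)$. For a single weight $f$, Lemma \ref{lem:geom}(i) and the invariance of $dg$ give
\begin{equation}\label{eq:avg}
\int_{E_A(Y)}|F_{Q,t}(g;f)|^2dg\ll\int_{E_{A'}(Y)}\int_{|\zeta|\le1}|F_{Q,t}(g\bar\tau_{\kappa\zeta};f)|^2\,d\zeta\,dg .
\end{equation}

Since $\kappa$ is small, \eqref{eq:tilt} shows that only vectors of $\cV g$ in a fixed $Q$-box contribute when $|\zeta|\le2$. For these vectors, $D^{it}$ is $e^{-iP\zeta\cdot x}$ times a function of $(\zeta,x,b/Q)$ with bounded derivatives of each order. This is where we use $|t|\kappa^2\le1$. Multiply by a cutoff in $\zeta$ and expand in a Fourier series in $\zeta$. For $|\zeta|\le1$ we obtain
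\[
F_{Q,t}(g\bar\tau_{\kappa\zeta};f)=\sum_{m\in\mathbb Z^n}\frac{e^{im\cdot\zeta}}{(1+|m|)^{n+1}}\sum_{v\in\cV g}f_m(x,b/Q)\,b^{it}e^{-iP\zeta\cdot x},
\]
where the $f_m$ lie in a bounded family.

Fix $\omega\in C_c^\infty(\R^n)$ with $|\hat\omega|\ge1$ on the unit ball. By Plancherel's theorem, as in Gallagher's lemma \cite{Gal},
\[
\int_{|\zeta|\le1}\Big|\sum_vf_m(x,b/Q)b^{it}e^{-iP\zeta\cdot x}\Big|^2d\zeta
\ll\int_{\R^n}\Big|\sum_vf_m(x,b/Q)\,\omega(Px-u)\,b^{it}\Big|^2du .
\]
The sum on the right equals $P^{it}F_{Q/P,t}(ga_P\tau_u;f_{m,u})$, where
\[
f_{m,u}(x,b)=f_m\big((x+u)/P,\,b\big)\,\omega(x).
\]
These weights again lie in a bounded family. The sum vanishes unless $|u|\ll P$ and $\cV ga_P\tau_u$ contains a central vector. In that case $ga_P\tau_u\in E_{A''}(YP)$ by Lemma \ref{lem:geom}(ii). Integrating over $g$ and then over $u$, we bound \eqref{eq:avg} by
\[
P^n\int_{E_{A''}(YP)}F^*_{Q/P,t}(g)^2\,dg .
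\]
Dividing by $Q^n$ completes the proof.
\end{proof}

Since $J_t$ decreases with $Y$, the lemma has two consequences. First, $J_t(Q,1)\ll J_t(Q/P,1)$. Applying this $\lceil2/\eps\rceil$ times with equal values of $P$, we reach $J_t(1,1)\ll1$. This proves Theorem \ref{thm:ms}(ii).

Second, if $H\le|t|$ and $P\le\min(Q,H^{1/2})$, then
\[
J_t(Q,H)\le J_t(Q,H/P)\ll J_t(Q/P,H).
\]
Iterating in the same way gives
\begin{equation}\label{eq:mono}
M(Q,H)\ll M(Q_0,H)\qquad(1\le Q_0\le Q\le H^{1/\eps}).
\end{equation}

\subsection{Counting Pairs}

\begin{lemma}\label{lem:pairs}
Let $Q,H\ge1$. Let $R$ run over the numbers $Q,Q/2,Q/4,\dots$ that are at least $1$, and for each $R$ choose any $Y_R\in[1,H]$. Then
\[
M(Q,H)\ll(QH)^{\sigma-n}+\frac1H\sum_R\int_{|t|\le Y_R}J_t(R,Y_R)\,dt .
\]
\end{lemma}

\begin{proof}
\textbf{Opening the square.} Choose an integrable $\phi\ge0$ with $\phi\ge1$ on $[-2,2]$ and $\hat\phi$ supported in $[-1,1]$. Use \eqref{eq:nosup}, and integrate against $\phi(t/H)$. This gives
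\[
\frac1H\int_{|t|\le2H}F^*_{Q,t}(g)^2dt\ll\#\big\{v,v'\in\cV g\text{ in a $Q$-box}:|\log(b/b')|\le1/H\big\}.
\]
By Lemma \ref{lem:apriori} with $m=1$, the pairs with $v=v'$ contribute $O((QH)^{\sigma-n})$ to $M(Q,H)$.

\textbf{Magnifying.} By \eqref{eq:sep}, every other pair has $1/Q\ll|x-x'|\ll1$. So $P|x-x'|\asymp1$ for some power of two $P\in[1,Q]$. Let $\nu_{R,h}(g)$ count the pairs in $\cV g$ that lie in an $R$-box and satisfy
\[
|x-x'|\ge1/C,\qquad|\log(b/b')|\le h,
\]
where $C$ is a large constant. With $R=Q/P$, our pair is counted by $\nu_{R,1/H}(ga_P\tau_u)$ whenever $|u-Px|\le1$. Integrate over $g\in E_A(H)$ and $|u|\ll P$, and apply Lemma \ref{lem:geom}(ii). Writing $Y=Y_R\le HP$, we see that the pairs belonging to $P$ contribute
\begin{equation}\label{eq:off}
\ll\frac1{R^n}\int_{E_{A'}(Y)}\nu_{R,1/H}(g)\,dg .
\end{equation}

\textbf{Tilting.} By Lemma \ref{lem:geom}(i), after enlarging $A'$ we may replace the integrand in \eqref{eq:off} by the average of $\nu_{R,1/H}(g\bar\tau_\zeta)$ over $|\zeta|\le c/Y$. Here $c>0$ is small in terms of $C$. Consider a pair in $\cV g$ that is counted for some such $\zeta$. By \eqref{eq:tilt}, it lies in a slightly larger $R$-box and has $|x-x'|\ge1/(2C)$. Since $Y\le H$, it also has $|\log(b/b')|\ll1/Y$.

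As a function of $\zeta$, the quantity $\log(bD/b'D')$ has gradient $-2(x-x')+O(c)$. Its derivative in the direction of $x'-x$ is therefore $\gg1$ throughout the ball $|\zeta|\le c/Y$. So it lies in $[-1/H,1/H]$ for a proportion $O(Y/H)$ of these $\zeta$. The average is thus
\begin{equation}\label{eq:coarse}
\ll\frac YH\cdot\#\big\{v,v'\in\cV g\text{ in an $R$-box}:|\log(b/b')|\le C'/Y\big\}.
\end{equation}

\textbf{Returning to frequencies.} Choose a weight $f\ge0$ such that $f(x,b/R)\ge1$ on this box. Choose an integrable $\phi_1\ge0$ with $\phi_1\ge1$ on $[-C',C']$ and $\hat\phi_1$ supported in $[-1,1]$. The number of pairs in \eqref{eq:coarse} is at most
\[
\sum_{v,v'}f(x,b/R)f(x',b'/R)\,\phi_1\big(Y\log(b/b')\big)\ll\frac1Y\int_{|t|\le Y}|F_{R,t}(g;f)|^2dt .
\]
Hence \eqref{eq:off} is $\ll H^{-1}\int_{|t|\le Y}J_t(R,Y)\,dt$, as required.
\end{proof}

\subsection{Proof of Theorem \ref{thm:ms}(i)}
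Call a number $\alpha\ge1-\mu$ \emph{admissible} if, for all data,
\[
M(H^{1/\sigma},H)\ll H^{\alpha-1}\qquad(H\ge1).
\]
Admissible numbers are nonnegative by \eqref{eq:sigma}. Note the identity
\begin{equation}\label{eq:ident}
2\sigma-n-\sigma(n-\sigma)=\sigma(1-\mu).
\end{equation}
Together with Lemma \ref{lem:apriori}, it shows that $2-\mu$ is admissible. By \eqref{eq:mono}, it suffices to prove that the infimum $\alpha_0$ of the admissible numbers is $1-\mu$.

Let $\alpha$ be admissible, and fix $0<\theta<1$ and a small $\eps>0$. Apply Lemma \ref{lem:pairs} with
\[
Q=H^{1/\sigma},\qquad Y_R=R^{\sigma\theta}\le H^\theta .
\]
The diagonal term is $H^{-\mu}$. For each $R$ we split the integral over $t$ at $|t|=R^\eps$.

By Lemma \ref{lem:apriori} and \eqref{eq:ident}, the range $|t|\le R^\eps$ contributes
\[
\ll R^{\eps+2\sigma-n}Y_R^{\sigma-n}=R^{\eps+\sigma(1-\mu)+\sigma(1-\theta)(n-\sigma)}\le H^{(1-\mu)+(1-\theta)+\eps}.
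\]
Cover the remaining range by dyadic intervals $H_1\le|t|\le2H_1$ with $R^\eps\le H_1\le Y_R$. On each of them $J_t(R,Y_R)\le J_t(R,H_1)$, and $H_1^{1/\sigma}\le R\le H_1^{1/\eps}$. By \eqref{eq:mono} and the admissibility of $\alpha$, each interval contributes
\[
\ll H_1M(R,H_1)\ll H_1M(H_1^{1/\sigma},H_1)\ll H_1^\alpha\le H^{\theta\alpha}.
\]

There are $O(\log^22H)$ pairs $(R,H_1)$. Hence every number greater than
\[
\max\{(1-\mu)+(1-\theta),\ \theta\alpha\}
\]
is admissible. Letting $\alpha$ decrease to $\alpha_0$, we get $\alpha_0\le\max\{(1-\mu)+(1-\theta),\ \theta\alpha_0\}$ for every $\theta<1$. If $\alpha_0>1-\mu\ge0$, this fails for $\theta$ close to $1$. So $\alpha_0=1-\mu$. \qed

\section{Counting}\label{sec:count}

Both main theorems follow by inserting Theorem \ref{thm:ms} into Proposition \ref{prop:reduce}. For Theorem \ref{thm:main} we need one more estimate, proved in \S\ref{ss:split}. Write $M_0$ and $M_1$ for the quantity $M$ formed with $\cV_0$ and $\cV_1$.

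\begin{proposition}\label{prop:split}
There are data $(\cF,A)$ such that, for all large $H$, all $Q\ge1$ and $T=Q^2H$,
\[
\frac1H\int_{H\le|t|\le2H}|Z_T(t)|\,dt\ll(TH)^{n/2}\,M_0(Q,H)^{1/2}M_1(Q,H)^{1/2}.
\]
\end{proposition}

\subsection{Proof of Theorem \ref{thm:main}}
Put $\sigma_0=\delta$ if $n\ge3$, and $\sigma_0=\max(\delta,\sqrt2)$ if $n=2$. By Lemma \ref{lem:dim}, every $\sigma\in(\sigma_0,n)$ satisfies \eqref{eq:sigma}. Apply Proposition \ref{prop:reduce} with $U=T^{\sigma/(\sigma+2)-2\eps}$.

Let $T^\eps\le H\le UT^\eps$ and $T'\asymp T$. For large $T$, the number $Q=(T'/H)^{1/2}$ satisfies $H^{1/\sigma}\le Q\le H^{1/\eps}$. Proposition \ref{prop:split} and Theorem \ref{thm:ms}(i) give
\[
\int_{H\le|t|\le2H}|Z_{T'}(t)|\,\frac{dt}{|t|}\ll T^{n/2}H^{n/2-\mu+\eps}.
\]
Now $\mu\le1\le n/2$ and $H\le T^{\sigma/(\sigma+2)}$. Also
\[
\frac n2+\Big(\frac n2-\mu\Big)\frac{\sigma}{\sigma+2}=\sigma-\frac{\sigma}{\sigma+2}.
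\]
Summing over dyadic $H$, we bound the integral in Proposition \ref{prop:reduce} by $O(T^{\sigma-\sigma/(\sigma+2)+2\eps})$. The term $T^\delta/U$ obeys the same bound.

Let $\sigma$ decrease to $\sigma_0$. The remainder is then $O(T^{\Theta+\eps})$ for every $\eps>0$, where
\[
\Theta=\max\Big\{\frac n2,\ \sigma_0-\frac{\sigma_0}{\sigma_0+2}\Big\}.
\]
If $\sigma_0=\delta$, this equals $\delta-\eta$. Otherwise $n=2$ and $\delta<\sigma_0=\sqrt2$. Since $\sqrt2-\sqrt2/(\sqrt2+2)=1$, in that case $\Theta=1=\delta-\eta$ as well. \qed

\subsection{Proof of Theorem \ref{thm:ae}}
Replacing $\cP$ by one of its images, we may assume that it is bounded and normalized as in \S\ref{sec:prelim}. The set of $g$ for which $\cP g$ is bounded is open and of full measure. Let $\Omega$ be a compact subset of it. Then $\Omega$ maps into some $E_A(1)$ with bounded multiplicity, and the balls of positive bend in $\cP g$ lie in a fixed bounded set for $g\in\Omega$.

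Take $\cV=\cV_1$. There is thus a bounded family $\cF$ such that the sums $Z_{T'}(t)$ for $\cP g$ satisfy $|Z_{T'}(t)|\le F^*_{Q,t}(g)$ whenever $g\in\Omega$ and $Q/2\le T'\le4Q$. Theorem \ref{thm:ms}(ii) and Minkowski's inequality give
\[
\bigg\|\int_{Q^\eps\le|t|\le Q^{n+1}}F^*_{Q,t}\,\frac{dt}{|t|}\bigg\|_{L^2(\Omega)}\ll Q^{n/2}\log Q .
\]
By Chebyshev's inequality and the Borel--Cantelli lemma, for almost every $g\in\Omega$ the inner integral is at most $Q^{n/2+\eps}$ for all large powers of two $Q$. For $Q\le T\le2Q$, apply Proposition \ref{prop:reduce} to $\cP g$ with $U=T^n$. The remainder is $O_g(T^{n/2+(n+3)\eps})$. Countably many choices of $\Omega$ and $\eps$ finish the proof. \qed

\subsection{Proof of Proposition \ref{prop:split}}\label{ss:split}
Fix a weight $f\ge0$ that is positive on $\{0\}\times(\operatorname{supp}\psi\cup\{2\})$. Consider pairs $(v,v')$ with $q(v)=1$ and $v'\in eG$. Let $(b,x)$ be the coordinates of $v$, and let $(b',x')$ be those of $v'j_H$. Define
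\[
K_0(v,v')=f(x,b/Q)\,f(x',b'/Q).
\]
On its support $v'=b'(|x'|^2/H,\,x',\,H)$, so
\begin{equation}\label{eq:m}
m:=-\langle v,v'\rangle=\frac{Hbb'}2\Big(1-\frac{2x\cdot x'}H+\frac{X|x'|^2}{H^2}\Big).
\end{equation}

\textbf{Normalizing.} For $m>0$, put
\[
\Phi(m)=\int_GK_0(vg,eg)\,dg,\qquad v=(m,0,-1/m).
\]
Translations fix $e$, so any ball of bend $m$ could be used in place of $v$. We claim that on $\operatorname{supp}\psi$ the function $m_1\mapsto H^n\Phi(Tm_1)$ is bounded below and has bounded derivatives of each order, uniformly for large $H$ and $Q\ge1$.

Use Bruhat coordinates $g=ka_y\bar\tau_\zeta\tau_u$ with $k\in O(n)$. In these coordinates $dg$ is proportional to $dk\,\frac{dy}y\,d\zeta\,du$, and $k$ fixes both $v$ and $e$. We compute
\begin{gather*}
b(vg)=\frac my-\frac{|\zeta|^2y}m,\qquad x(vg)=\frac{y\zeta}{m\,b(vg)}-u,\\
eg=2y\big(|\zeta|^2,\ -\zeta-|\zeta|^2u,\ 1+2u\cdot\zeta+|u|^2|\zeta|^2\big).
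\end{gather*}
On the support of the integrand, $2y|\zeta|^2=b'|x'|^2/H\ll Q/H$. Since $m\asymp T$, the condition $b(vg)\asymp Q$ then forces $y\asymp HQ$. It follows that $|\zeta|\ll1/H$ and $|u|\ll1$.

Substitute $y=HQy_1$, $\zeta=\zeta_1/H$ and $m=Tm_1$. The new variables range over a fixed compact set, and
\[
(x,b/Q)=(-u,\ m_1/y_1)+O(1/H),\qquad(x',b'/Q)=(-\zeta_1,\ 2y_1)+O(1/H).
\]
The same error bounds hold for all derivatives. Up to a constant factor, $H^n\Phi(Tm_1)$ is therefore
\[
\iiint f(-u,m_1/y_1)\,f(-\zeta_1,2y_1)\,\frac{dy_1}{y_1}\,d\zeta_1\,du+O(1/H),
\]
again with all derivatives. The integral is positive for $m_1\in\operatorname{supp}\psi$, which proves the claim.

\textbf{Unfolding.} With $m$ as in \eqref{eq:m}, let
\[
K(v,v')=K_0(v,v')\,\frac{\psi(m/T)\,m^{it}}{\Phi(m)} .
\]
Since $m$ is $G$-invariant, $\int_GK(v_Bg,eg)\,dg=\psi(b(B)/T)\,b(B)^{it}$. Summing over $B$ gives
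\[
Z_T(t)=|\Gamma_e|\int_{\Gamma\bk G}\ \sum_{v\in\cV_1g}\ \sum_{v'\in\cV_0g}K(v,v')\,dg .
\]

\textbf{Separating the variables.} Let $|t|\le2H$. The last factor in \eqref{eq:m}, raised to the power $it$, then has bounded derivatives of each order. By the claim,
\[
K(v,v')=H^n\,b^{it}\,b'^{\,it}\,\Psi(x,b/Q,x',b'/Q),
\]
where $\Psi$ lies in a bounded family of smooth compactly supported functions. Expand $\Psi$ in a Fourier series, as in the proof of \eqref{eq:nosup}. This writes it as a combination of products of two weights from a bounded family $\cF$, with coefficients whose absolute values have bounded sum. Marking the choice of $\cV$ by a superscript, we obtain
\[
|Z_T(t)|\ll H^n\int_{\Gamma\bk G}F^{*,1}_{Q,t}(g)\,F^{*,0}_{Q,t}(gj_H)\,dg .
\]
By Lemma \ref{lem:geom}(iii), the integrand vanishes outside some $E_A(H)$. Moreover $E_A(H)j_H=E_A(H)$. Cauchy--Schwarz in $g$ and $t$ now gives
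\[
\frac1H\int_{H\le|t|\le2H}|Z_T(t)|\,dt\ll H^nQ^n\,M_0(Q,H)^{1/2}M_1(Q,H)^{1/2},
\]
and $H^nQ^n=(TH)^{n/2}$. \qed

\end{document}
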